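\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\def\Ot{\widetilde{O}}

\begin{document}

\title{Planar Three-Centers in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show how to cover $n$ points in the plane by three congruent disks of
minimum radius in time $O(n\log^{O(1)}n)$. The algorithm is exact and
deterministic. It accepts arbitrary real coordinates, and its running time
does not depend on their spread or precision. The best bound we know how to
obtain from earlier published work is nearly cubic.
\end{abstract}

\section{Introduction}

A \emph{$k$-center} of a planar point set is a family of $k$ congruent disks,
as small as possible, whose union contains the set. A one-center can be
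found in linear time \cite{Meg-LP}. For two-centers, near-quadratic
algorithms such as that of Agarwal and Sharir \cite{AS} were followed by the
near-linear algorithm of Sharir \cite{Sha}, by the improvements of Eppstein
\cite{Epp-2C} and Chan \cite{Cha}, and eventually by the optimal $O(n\log n)$
bound of Cho, Oh, Wang, and Xue \cite{COWX}.

Whether three-centers can also be found in near-linear time has remained
open. The general methods of Hwang, Lee, and Chang \cite{HLC} and of Agarwal
and Procopiuc \cite{AP} take time $n^{O(\sqrt k)}$ and are not aimed at small
$k$. Trying $O(n^2)$ placements of one disk, and running a two-center
algorithm for each, takes nearly cubic time. Near-quadratic algorithms are
known for points in convex position \cite{CLA}, and for the related problem of
forming three clusters of minimum diameter \cite{HR}. On the other hand,
Blank et al.\ \cite{BBC} reduce 3SUM to the six-center problem, so near-linear
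time cannot be expected for every fixed $k$.

Here we settle the case $k=3$, with a deterministic algorithm that takes time
$\Ot(n)$. The tilde hides a fixed power of $\log n$. We use the model
customary for parametric search, a real RAM that can solve algebraic problems
of constant size in constant time. No general position is assumed.

The plan resembles Eppstein's algorithm for incremental and decremental
width \cite{Epp-W}. That algorithm optimizes over pairs of hull features
without listing the pairs. It uses the fact that the partners of a feature
form a contiguous range, searches such ranges in a tree of convex structures,
and gains its efficiency from the monotonicity of the updates. We do the same
with pairs of disks. We restrict two disks to sequences of $O(n)$ positions,
and split the points left for the third disk into sets that change
monotonically along these sequences. Helly's theorem then describes the
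compatible pairs of positions by contiguous ranges. Points that all three
disks might cover need a further search in a tree, and nearly tangent disks
need a geometric analysis that works at all scales at once.

We borrow from the two-center algorithms \cite{Sha,Epp-2C,Cha}. They
introduced the ideas of trying a constant number of approximate
configurations, sorting around a common point of two disks, and sliding a
center along the boundary of an intersection of disks.

\section{Ranges and Schedules}

Until Theorem~\ref{thm:opt}, the radius is $1$. Let $P$ be the input set. A
\emph{cover} is a triple $D_1,D_2,D_3$ of closed unit disks whose union
contains $P$; the centers are called $c_1,c_2,c_3$. Write $B(p,\rho)$ for the
disk of radius $\rho$ about $p$, and put $B(p)=B(p,1)$ and
$K(X)=\bigcap_{p\in X}B(p)$. A set $X$ \emph{fits} if it lies in a unit
disk, that is, if $K(X)\ne\emptyset$. By Helly's theorem, a finite set fits
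whenever all its subsets of at most three points do.

Suppose $o$ is interior to two distinct unit disks $D,D'$. The rays from $o$
through the two crossings of their boundaries cut the plane into two sectors.
Within one of them $D$ contains $D'$, and within the other $D'$ contains $D$.
We call these the \emph{sectors} of $D$ and of $D'$, respectively.

The first lemma is standard; see \cite{HS,Rei,Sha}. A \emph{range} is a
contiguous part of a list.

\begin{lemma}\label{lem:range}
A list of $n$ points can be preprocessed in time $\Ot(n)$ so that the
following queries take polylogarithmic time. Let $X$ be a union of $O(1)$
ranges of such lists, and let $C$ be the intersection of $K(X)$ with $O(1)$
halfplanes. Decide whether $C$ is empty, and if not, find its extreme points
in a given direction or its tangents from a given exterior point.
\end{lemma}

\begin{proof}
Build a balanced tree on the list. For the set $Y$ below each node, store the
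upper and lower chains of $K(Y)$, which can be read from the farthest-point
Voronoi diagram of $Y$ \cite{EKS}. A query involves $O(\log n)$ chains.

On any vertical line in their common domain, binary searches give the lowest
upper chain and the highest lower chain, with their one-sided slopes. If the
line misses $C$, the concavity of the difference of these envelopes tells us
on which side $C$ can lie. Otherwise, the slopes at the best point of the
cross-section tell us on which side the desired point lies. So a binary
search among the vertices of each chain reduces that chain to one arc. We
finish by brute force on the $O(\log n)$ remaining arcs.
\end{proof}

A \emph{schedule} consists of a nonempty sequence of $O(n)$ \emph{positions}
and, for each point $p$, a possibly empty interval $I_p$ of positions, such
that each set $\{p:i\in I_p\}$ fits. It \emph{captures} $X$ if one of these
sets contains $X$.

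\begin{lemma}\label{lem:runs}
Given a list of points, we can find in time $\Ot(n)$ a schedule that captures
every range that fits.
\end{lemma}

\begin{proof}
Position $i$ is given the longest fitting range $[i,e(i)]$, found by binary
search. Since $e$ is nondecreasing, each point belongs to an interval of
positions.
\end{proof}

For a direction $d$, the \emph{rear semicircle} of $B(c)$ consists of the
points $c+v$ with $|v|=1$ and $v\cdot d\le0$.

\begin{lemma}\label{lem:track}
Given a rectangle $Z$ and a direction $d$, let $F$ be the set of points of $P$
that lie on the rear semicircle of some disk centered in $Z$. In time $\Ot(n)$
we can find a schedule that captures $P\cap B(c)$ for every $c\in Z$ with
$F\subset B(c)$.
\end{lemma}

\begin{proof}
Let $C=Z\cap K(F)$. A disk moving in direction $d$ can lose a point only
through its rear semicircle, so it loses no point of $P$ while its center
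stays in $C$. Let $I_p$ be the projection of the convex set $C\cap B(p)$
along $d$. This is an interval, and Lemma~\ref{lem:range} finds it. The
points whose intervals contain a given value all lie in one disk, centered at
the foremost point of $C$ that projects to that value. If $c\in C$, the
projection of $c$ lies in $I_p$ for every $p\in P\cap B(c)$. It suffices to
keep the interval endpoints, in sorted order, as positions.
\end{proof}

\section{Finding Compatible Positions}

Two schedules, with intervals $I_p$ and $J_p$, define a grid. Its columns $i$
are the positions of the first and its rows $j$ are those of the second. A
point $p$ is \emph{exposed} at the cell $(i,j)$ if $i\notin I_p$ and
$j\notin J_p$. The cells at which $p$ is exposed form at most four
rectangles, each touching a corner of the grid.

We never build the grid. Instead we list \emph{forbidden} rectangles. Given
$m$ of them, a sweep with a segment tree finds a cell outside their union, if
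there is one, in time $O(m\log m)$.

\begin{lemma}\label{lem:four}
Consider a grid with $m$ rows and columns in total. Suppose $A(i)$ grows and
$A'(i)$ shrinks with $i$, while $C(j)$ grows and $C'(j)$ shrinks with $j$,
and each set is a range of a preprocessed list. The cells at which
$A(i)\cup A'(i)\cup C(j)\cup C'(j)$ does not fit form a union of $O(m)$
rectangles, which can be found in time $\Ot(m)$.
\end{lemma}

\begin{proof}
By Helly's theorem, the union of the four sets fits if and only if the union
of every three does. For a fixed column $i$, the rows for which
$A(i)\cup A'(i)\cup C(j)$ fits form a prefix, and those for which
$A(i)\cup A'(i)\cup C'(j)$ fits form a suffix. Two binary searches therefore
give two forbidden rectangles in that column. The other two triples are
handled in the same way in each row.
\end{proof}

\begin{lemma}\label{lem:conflict}
Suppose we are given two schedules, a set $M\subset P$, and a closed, possibly
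empty, interval $H_p$ for each $p\in M$. The cells at which the intervals of
the exposed points of $M$ have no common point form a union of $O(n\log n)$
rectangles, which can be found in time $\Ot(n)$.
\end{lemma}

\begin{proof}
If $H_p$ is empty, forbid the cells at which $p$ is exposed. It remains to
forbid the cells that expose two points with disjoint intervals. Sort the
endpoints, placing left endpoints first in case of ties, and build a balanced
tree on them. For a node, let $L$ be the set of points with a right endpoint
under its left child, and $R$ the set of those with a left endpoint under its
right child. The products $L\times R$ list exactly the disjoint pairs, and
$\sum(|L|+|R|)=O(n\log n)$.

In column $i$, the rows that expose no point of $L$ form the interval
$\bigcap\{J_p:p\in L,\ i\notin I_p\}$. It changes at most $2|L|$ times as $i$
increases, and can be maintained with two heaps. The same holds for $R$.
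Hence the cells that expose a point of each set form $O(|L|+|R|)$ rectangles.
\end{proof}

The next lemma deals with points whose need for the third disk depends on
both of the other disks.

\begin{lemma}\label{lem:search}
Consider a grid with $O(n)$ rows and columns and $\Ot(n)$ forbidden
rectangles. Let $S$ be a fixed set of points, and let $U(i)$ and $V(j)$ be
ranges that shrink with $i$ and $j$. Put $E(i,j)=S\cup U(i)\cup V(j)$. Each
point of a set $M$ is given $O(1)$ rectangles, each meeting the first or last
column, and $M(i,j)$ is the set of points with a rectangle containing $(i,j)$.
All these sets have size $O(n)$.

Suppose that $E(i,j)\cup M(i,j)$ fits at some unforbidden cell. Then in time
$\Ot(n)$ we can find an unforbidden cell at which $E(i,j)$ fits and
$E(i,j)\cup\{m\}$ fits for every $m\in M(i,j)$.
\end{lemma}

\begin{proof}
Build a segment tree on the rows, and store each rectangle of either kind at
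the $O(\log n)$ nodes that make up its set of rows. Let $M_v(i)$ be the set of
points with a rectangle that is stored at node $v$ and meets column $i$. At
$v$, sort the rectangles that meet the first column by their right ends, and
the others by their left ends. Then $M_v(i)$ is a union of two ranges.

For a row $j$ below $v$, say that $(i,j)$ \emph{passes} $v$ if no forbidden
rectangle stored at $v$ meets column $i$, and $E(i,j)\cup M_v(i)$ fits. The
cell in the hypothesis passes all nodes on the path from the root to its row.
Conversely, any cell that does so is a valid answer.

Let $f_v(i)$ be the largest row $j$ below $v$ such that $(i,j)$ passes every
node from $v$ down to $j$, or $-\infty$ if there is none. Let $g_v$ be the
maximum of the functions $f$ at the children of $v$; at a leaf, let $g_v$ be
the row of that leaf. Passing $v$ is preserved when $j$ increases. Therefore
$f_v(i)=g_v(i)$ if $g_v(i)$ is finite and $(i,g_v(i))$ passes $v$, and
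$f_v(i)=-\infty$ otherwise.

Let $n_v$ count the rectangles stored in the subtree of $v$. Their left and
right ends cut the columns into $O(n_v+1)$ intervals. Within one interval, the
rectangles of the subtree that meet column $i$ do not change, so passing any
node of the subtree is also preserved when $i$ increases. Thus $g_v$ is
nondecreasing there, and the columns for which $(i,g_v(i))$ passes $v$ form a
suffix of the interval. One binary search finds this suffix.

We can therefore compute the step functions $f_v$ from the leaves upward. The
function $f_v$ has $O(n_v+1)$ more steps than those of its children together.
Since $\sum_v n_v=\Ot(n)$ and the tree has logarithmic depth, the total size
and time are $\Ot(n)$. Any finite value at the root gives an answer.
\end{proof}

\section{Four Kinds of Cover}

Each lemma in this section assumes that an unknown cover $D_1,D_2,D_3$ exists,
and that we are given some information about it. The cover found may be a
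different one.

\begin{lemma}\label{lem:triple}
Given three schedules that capture $P\cap D_1$, $P\cap D_2$, and $P\cap D_3$,
we can find a cover in time $\Ot(n)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:conflict} with $M=P$, taking the intervals $H_p$ from the
third schedule. At an unforbidden cell, one position of that schedule
contains all the exposed points.
\end{proof}

\begin{lemma}\label{lem:chain}
Suppose we are given two schedules and a partition of $P$ into sets $N,U,V$.
Suppose that at some cell $(i,j)$ no point of $N$ is exposed, and $D_2$
contains $\{p\in U:i\notin I_p\}$ and $\{p\in V:j\notin J_p\}$. Then we can
find a cover in time $\Ot(n)$.
\end{lemma}

\begin{proof}
Let $A(i)$ consist of the points of $U$ whose intervals are empty or end
before $i$, and $A'(i)$ of those whose intervals begin after $i$. These are
ranges of two sorted lists. Define $C(j)$ and $C'(j)$ similarly from $V$.
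Forbid the rectangles of Lemma~\ref{lem:four} and those that expose a point
of $N$. Any remaining cell gives a cover.
\end{proof}

\begin{lemma}\label{lem:fan}
Given a point $o$ interior to all three disks, we can find a cover in time
$\Ot(n)$.
\end{lemma}

\begin{proof}
Discard repeated disks, and label each direction from $o$ by the disk that
extends farthest in that direction. Two circles cross at most twice, so the
cyclic sequence of labels has no subsequence $a,b,a,b$. It therefore has
length at most three, or has the form $1,2,3,2$ after renaming.

Sort $P$ around $o$, placing $o$ itself anywhere if it belongs to $P$, and
extend the indices periodically. Let $[i,e(i)]$ be the longest fitting range
that starts at $i$ and has at most $n$ points. If three fitting ranges
contain $P$, we find them by taking three greedy steps from every $i$.

Otherwise, let $i\in[1,n]$ and $j\in(i,i+n)$ be the starts of the ranges with
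labels $1$ and $3$. Then $e(i)<j$ and $e(j)<i+n$, since three ranges do not
suffice. The two gaps $(e(i),j)$ and $(e(j),i+n)$ lie in $D_2$. A two-level
range tree decomposes the pairs $(i,j)\in[1,n]\times[1,2n]$ satisfying these
two inequalities into products $X\times Y$, with
$\sum(|X|+|Y|)=O(n\log^2n)$. Each product comes with integers $g,g'$ such that
$e(i)\le g<j$ and $e(j)\le g'<i+n$ throughout. In each product, apply
Lemma~\ref{lem:four} to the ranges
\[
(g',i+n),\qquad (e(i),g],\qquad (g,j),\qquad (e(j),g'].
\]
An unforbidden cell exists in some product, and gives a cover.
\end{proof}

\begin{lemma}\label{lem:hub}
Suppose we are given schedules that capture $P\cap D_1$ and $P\cap D_3$, and a
partition of $P$ into sets $N,S,M$ and lists $U,V$, such that
\begin{enumerate}
\item $N\subset D_1\cup D_3$ and $S\subset D_2$;
\item a prefix of $U$ lies in $D_1$, a prefix of $V$ lies in $D_3$, and the
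rest of both lists lies in $D_2$;
\item $M$ fits, and $M\cup\{v\}$ fits for each $v\in U\cup V$.
\end{enumerate}
Then we can find a cover in time $\Ot(n)$.
\end{lemma}

\begin{proof}
Let $(i^*,j^*)$ be a cell at which the two sets are captured. Let $U(i)$ be
what remains of $U$ after removing the longest prefix whose intervals all
contain $i$. Define $V(j)$ similarly, and let $M(i,j)$ be the set of exposed
points of $M$. At $(i^*,j^*)$, the set
\[
W(i,j)=S\cup U(i)\cup V(j)\cup M(i,j)
\]
lies in $D_2$. Forbid the cells that expose a point of $N$. It is enough to
find an unforbidden cell at which $W(i,j)$ fits.

We first forbid further cells, so that $S\cup\{m,m'\}$ fits for any
$m,m'\in M(i,j)$ at each remaining cell. Choose $z\in K(M)$. If $z\in K(S)$
there is nothing to do. Otherwise, let $H_m$ be the set of directions of the
rays from $z$ that meet $K(S)\cap B(m)$. These sets are intervals within a
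common angle of less than $\pi$. If a ray meets $K(S)\cap B(m)$, then its
first point in $K(S)$ lies in $B(m)$, because $z\in B(m)$. So
$H_m\cap H_{m'}\ne\emptyset$ implies that $S\cup\{m,m'\}$ fits. Forbid the
rectangles of Lemma~\ref{lem:conflict}. The cell $(i^*,j^*)$ survives, since
the direction from $z$ to $c_2$ belongs to $H_m$ for all $m\in M(i^*,j^*)$.

The columns that remove any given prefix of $U$ form an interval. Hence
$U(i)$ first shrinks and then grows. Cut the columns into two parts
accordingly and reverse the second part, and do the same with the rows. Apply
Lemma~\ref{lem:search} to each of the four subgrids. At least one returns a
cell $(i,j)$.

Consider at most three points of $W(i,j)$. If at most one is in $M$, they fit
by Lemma~\ref{lem:search}. If two are in $M$ and one is in $S$, they fit
because the cell is not forbidden. In all other cases they fit by
condition~3. By Helly's theorem, $W(i,j)$ fits.
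\end{proof}

\section{Guessing the Configuration}\label{sec:guess}

We will show that a constant number of attempts always suffices to produce
the information required above.

Greedily choose a maximal set of \emph{anchors} in $P$ at pairwise distances
greater than $2$. If a fourth anchor appears, no cover exists. We may assume
that each disk of a cover meets $P$, so each center is within distance $3$ of
an anchor.

The proofs in this section and in Theorem~\ref{thm:dec} describe finitely many
procedures. Each \emph{guesses} a bounded number of real parameters, and makes
a bounded number of discrete choices, such as an anchor or a reflection. For
an integer $k$, algorithm $\mathcal A_k$ runs every procedure with all discrete
choices and all parameter values in $\{j/k: j\in\mathbb Z,\ |j|\le k^2\}$. It
abandons any run that reaches an undefined step, and checks any cover
returned. For fixed $k$ it takes time $\Ot(n)$ and never reports a false
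cover.

We claim that some $\mathcal A_k$ finds a cover whenever one exists. If not,
there is for each $k$ an input $P_k$, with a cover, on which $\mathcal A_k$
fails. We fix such a sequence of inputs and covers and suppress the index.
\emph{In the rest of this section and in the proof of Theorem~\ref{thm:dec},
limits and asymptotic notation refer to $k\to\infty$.} We pass to subsequences
freely, and assertions are meant for large $k$. A bounded quantity can be
guessed with error $o(1)$. A parameter can also be guessed that tends to $0$
or to $\infty$ as slowly as we wish. We say that \emph{we succeed} if
$\mathcal A_k$ finds a cover of $P_k$ for some $k$, which is the desired
contradiction.

\begin{lemma}\label{lem:split}
We succeed if we can guess a partition $P=U\cup V$ with $U\subset D_1\cup D_2$
and $V\subset D_3\cup D_2$. In particular, we succeed if we can guess a region
$\Phi\supset D_1$ with $\Phi\cap D_3\subset D_2$.
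\end{lemma}

\begin{proof}
We find a schedule that captures $U\setminus D_2$. The same method applies to
$V$, and Lemma~\ref{lem:chain} with $N=\emptyset$ then gives a cover. For the
last statement take $U=P\cap\Phi$.

Suppose $|c_1-c_2|$ is bounded away from zero. Guess a small square $Z$
containing $c_1$, and the direction $d$ of $c_2-c_1$ with error $o(1)$. The
rear semicircles of the disks centered in $Z$ miss $D_2$, so the points of $U$
on them lie in $D_1$. Apply Lemma~\ref{lem:track} to $U$.

Suppose instead that $|c_1-c_2|\to0$. If the disks are equal, any schedule
will do. Otherwise, guess a point within $o(1)$ of both centers. The two
sectors about it have angle $\pi+o(1)$, so one of the four axis-parallel rays
is interior to the sector of $D_2$. Sort $U$ by angle from that ray. The
points in the sector of $D_1$ form a range contained in $D_1$, and the others
lie in $D_2$. Apply Lemma~\ref{lem:runs}.
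\end{proof}

The difficult configurations have two nearly tangent disks. We say that $D_1$
and $D_3$ are in \emph{standard position} if we have guessed a Cartesian frame
and a scale $\sigma\to0$ for which
\[
c_1=(o(\sigma),\,1+o(\sigma^2)),\qquad c_3=(o(\sigma),\,-1+o(\sigma^2)).
\]
Then, uniformly for $p=(x,y)$ in any bounded region,
\begin{equation}\label{eq:std}
\begin{aligned}
|p-c_1|^2-1&=x^2+y^2-2y+o(\sigma|x|+\sigma^2),\\
|p-c_3|^2-1&=x^2+y^2+2y+o(\sigma|x|+\sigma^2).
\end{aligned}
\end{equation}
Define
\begin{align*}
Q&=[-\sigma,\sigma]\times[-\sigma^2,\sigma^2],\\
T&=\{x>\sigma,\ y\le-\sigma^2\}\ \cup\ \{|x|\le3\sigma,\ y\le-2+5\sigma^2\}.
\end{align*}
By \eqref{eq:std}, $D_1\setminus Q$ lies in $\{y>0\}$, $D_3\setminus Q$ lies
in $\{y<0\}$, and $T$ misses $D_1$.

\begin{lemma}\label{lem:std}
In standard position:
\begin{enumerate}
\item[(a)] If $P\cap T\subset D_3$, we can find a schedule that captures
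$P\cap D_3$.
\item[(b)] If $v=(x,y)\in D_1\cup D_3$ and $|y|\le2-400\sigma^2$, then
$Q\cup\{v\}$ fits.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), use Lemma~\ref{lem:track} with
$Z=\{|x|\le\sigma/2,\ |y+1|\le\sigma^2\}$. Choose $d$ so that the rear
semicircle of $B(c)$ has endpoints $c\pm(2\sigma,\sqrt{1-4\sigma^2})$ and
contains $c+(1,0)$. For $c\in Z$ this semicircle lies in $T$.

For (b), let $h=2-|y|$, so that $\sigma\le\sqrt h/20$. By \eqref{eq:std},
$x^2\le|y|h+o(\sigma|x|+\sigma^2)$, and so $|x|\le2\sqrt h$. Also
$|v|^2\le4-2h+o(h)$, and so $|v|\le2-h/3$. If $|v|\le1$, use the disk centered
at the origin. Otherwise let $z=(1-1/|v|)v$. Then $v\in B(z)$ and
$|z|\le1-h/3$. For $m\in Q$,
\[
|m-z|^2\le|z|^2+2\sigma|x|+4\sigma^2\le1-\frac h3+\frac h5+\frac h{100}<1.
\qedhere
\]
\end{proof}

First we treat a circle that passes through the point of near-tangency.

\begin{lemma}\label{lem:cross}
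Suppose that $D_1,D_3$ are in standard position, that $\partial D_2$ contains
a point $(o(\sigma),o(\sigma^2))$, and that $c_2=(-\xi,\zeta)$ with
$\xi/\sigma\to+\infty$. Then we succeed.
\end{lemma}

\begin{proof}
The hypotheses give $|c_2|^2=1+o(\sigma\xi)$. Hence $|\zeta|\le1-\xi^2/3$, and
\begin{equation}\label{eq:two}
|p-c_2|^2-1=x^2+y^2+2\xi x-2\zeta y+o(\sigma\xi).
\end{equation}
Let $G$ be the part of $D_2$ outside the interiors of $D_1$ and $D_3$. For
$(x,y)\in G$, equation \eqref{eq:std} gives
$x^2+y^2\ge2|y|-o(\sigma|x|+\sigma^2)$. Substituting in \eqref{eq:two} and
dividing by $2\xi$, we get
\[
x+\xi|y|/3\le o(|x|+\sigma).
\]
Thus $x\le o(\sigma)$. If $x\ge-40\sigma$, then $|y|=O(\sigma/\xi)=o(1)$. If
moreover $x\ge-\sigma$, then $|y|(2-|y|)\le\sigma^2+o(\sigma^2)$, so the point
is in $Q$. It follows that $G$ misses the region
\[
\Omega=\bigl(\{x\ge-\sigma\}\setminus Q\bigr)\ \cup\
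\{x\ge-40\sigma,\ |y|\ge1\}.
\]

Let $N=P\cap\Omega$ and $M=P\cap Q$. Then $N\subset D_1\cup D_3$. Since
$T\subset\Omega$ and $T$ misses $D_1$, Lemma~\ref{lem:std}(a) gives a schedule
for $D_3$. Reflecting in the $x$-axis gives one for $D_1$.

All other points of $P$ have $x<-\sigma$. Let $S$ consist of those that do not
fit together with $Q$. If such a point were in $D_1\cup D_3$, it would have
$|y|>2-400\sigma^2$ by Lemma~\ref{lem:std}(b). Then $|x|\le40\sigma$ by
\eqref{eq:std}, placing it in $N$. So $S\subset D_2$. Divide the remaining
points into $U$, those with $y>0$, and $V$, those with $y\le0$. Then
$U\subset D_1\cup D_2$ and $V\subset D_3\cup D_2$, and conditions 1 and~3 of
Lemma~\ref{lem:hub} hold.

Let $o_\pm=(-\sigma,\pm\sigma^2)$. By \eqref{eq:std} and \eqref{eq:two}, both
points are interior to $D_2$, while $o_+$ is interior to $D_1$ and $o_-$ is
outside $D_1$. Consider the sectors of $D_1$ and $D_2$ about $o_+$. The
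downward ray contains $o_-$, so it is interior to the sector of $D_2$. The
upward ray leaves $D_1$ at a point of $\Omega$. That point is not in $G$ and
hence not in $D_2$, so this ray is interior to the sector of $D_1$. Exactly
one ray between the sectors therefore points to the left. Sorting $U$
counterclockwise about $o_+$, from the upward ray, gives condition~2 for $U$.
Symmetrically, sort $V$ clockwise about $o_-$ from the downward ray.
Lemma~\ref{lem:hub} now applies.
\end{proof}

Next suppose that $c_2-c_3\to0$ and $c_2\ne c_3$. Given a frame, reflect it if
necessary so that $c_2$ is not to the right of $c_3$. Measure angles clockwise
from the upward direction, and put $\nu(\alpha)=(\sin\alpha,\cos\alpha)$. Write
$c_3-c_2=2\sin\psi\cdot\nu(\mu)$, with $\mu\in[0,\pi]$ and $0<\psi=o(1)$, and
let
\[
\theta=\mu-\pi/2-\psi,\qquad \phi=\mu-\pi/2+\psi.
\]
One crossing of the two circles is $e=c_3+\nu(\theta)=c_2+\nu(\phi)$. As seen
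from $c_3$, the sector $\Sigma$ of $D_3$ consists of the angles in
$[\theta,\pi+\phi]$. Thus
\[
D_2\cap\Sigma\subset D_3,\qquad D_3\setminus\Sigma\subset D_2.
\]
Given a scale $\sigma$, let $t=\lim\theta/\sigma$ and $u=\lim\phi/\sigma$, so
that $-\infty\le t\le u\le+\infty$. Reflecting in the $y$-axis and exchanging
the names of $D_2$ and $D_3$ replaces $(t,u)$ by $(-u,-t)$.

\begin{lemma}\label{lem:twins}
Suppose that $D_1,D_3$ are in standard position, that $0\ne c_2-c_3\to0$, and
that $t,u\in\{-\infty,0,+\infty\}$. If $t=u=0$, suppose also that $P$ has
diameter at most $4-800\sigma^2$. Then we succeed.
\end{lemma}

\begin{proof}
The upper semicircles of disks centered near $(0,1)$ miss $D_2\cup D_3$, so
Lemma~\ref{lem:track} gives a schedule that captures $P\cap D_1$. Note that
points within distance $O(\sigma)$ of the origin are seen from $c_3$ at angles
$O(\sigma)$. There are five cases.

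\emph{Case $t=+\infty$.} Then $Q$ misses $\Sigma$. Apply
Lemma~\ref{lem:split} with $\Phi=Q\cup\{y>0\}$.

\emph{Case $t=0$, $u=+\infty$.} Then $e=(o(\sigma),o(\sigma^2))$, and $c_2$
has abscissa $o(\sigma)-\sin\phi$. Apply Lemma~\ref{lem:cross}.

\emph{Case $t=-\infty$, $u=+\infty$.} Both $Q$ and $T$ lie in $\Sigma$. Hence
$P\cap Q\subset D_1\cup D_3$ and $P\cap T\subset D_3$. Obtain a schedule for
$D_3$ from Lemma~\ref{lem:std}(a). Apply Lemma~\ref{lem:chain} with
$N=P\cap Q$, putting each other point in $U$ if $y>0$ and in $V$ if $y\le0$.

\emph{Case $t=-\infty$, $u\le0$.} The point $w=(-\sigma,-2+\sigma^2)$ lies in
$D_3$. It is seen from $c_3$ at angle $\pi+\sigma+o(\sigma)$, outside
$\Sigma$, so $w\in D_2$ and $D_2\subset B(w,2)$. The halfplane
$\Phi=\{y\ge-\sigma^2\}$ contains $D_1$. It meets $B(w,2)$ only within
distance $O(\sigma)$ of the origin, and hence only inside $\Sigma$. So
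$\Phi\cap D_2\subset D_3$. Apply Lemma~\ref{lem:split} with $D_2$ and $D_3$
exchanged.

\emph{Case $t=u=0$.} Now $D_1,D_2$ are also in standard position. By the bound
on the diameter, either all of $P$ has $y\ge-2+400\sigma^2$ or all of $P$ has
$y\le2-400\sigma^2$.

In the first event, the points of $P\cap T$ have $x>\sigma$. Points of $D_2$
with $x>\sigma$ lie in $\Sigma$, so $P\cap T\subset D_3$.
Lemma~\ref{lem:std}(a) gives a schedule for $D_3$, and reflection in the
$y$-axis gives one for $D_2$. Apply Lemma~\ref{lem:triple}.

In the second event, let $F$ be the set of points of $P\setminus Q$ with
$y>0$, so that $F\subset D_1$. Let $M$ be the set of points $m\in P\cap Q$ for
which $F\cup\{m\}$ fits. Then $P\cap D_1\subset F\cup M$. Three points of
$F\cup M$ fit by definition if at most one is in $M$, and by
Lemma~\ref{lem:std}(b) otherwise. So $F\cup M$ fits. The remaining points lie
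in $D_2\cup D_3$, and we cover them with the $O(n\log n)$ two-center algorithm
of \cite{COWX}.
\end{proof}

It remains to find a suitable scale, which may be arbitrarily small. The
diameter of $P$ supplies it.

\begin{lemma}\label{lem:pinch}
If $c_2-c_3\to0$ and $|c_1-c_3|\to2$, then we succeed.
\end{lemma}

\begin{proof}
If $c_2=c_3$, use Lemma~\ref{lem:split} with $U=P$. Otherwise, guess a point
of $D_1$ and a point of $D_3$ whose distance tends to $4$, and add them to
$P$. The three disks still form a cover. Compute a diametral pair $p,q$ of
the enlarged set, and write $|p-q|=4-\gamma$, where $\gamma\to0$. After
renaming, $p\in D_1$ and $q\in D_3$. Use the frame in which
$p=-q=(0,2-\gamma/2)$.

We have $D_1\subset B(p,2)$ and $D_3\subset B(q,2)$. Let
$L=B(p,2)\cap B(q,2)$. Suppose that $L$ has at most one point, or misses
$D_1$, or misses $D_3$. Let $U=P\cap B(p,2)\setminus L$ and
$V=P\setminus B(p,2)$. Adding $P\cap L$ to one of these sets gives a
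partition for Lemma~\ref{lem:split}.

We may thus assume that $\gamma>0$ and that both disks meet $L$. Put
$\sigma=\sqrt\gamma$. Since $L\subset\{|y|\le\gamma/2\}$ and $q\in D_3$, the
ordinate of $c_3$ is within $\gamma/2$ of $-1$. The inequality $|c_3-q|\le1$
then bounds its abscissa by $\sqrt{2\gamma}$ in absolute value. The same
reasoning applies to $c_1$, so
\[
c_1=(O(\sigma),\,1+O(\sigma^2)),\qquad c_3=(O(\sigma),\,-1+O(\sigma^2)).
\]
If $t$ or $u$ is infinite, multiply $\sigma$ by a guessed factor that tends to
infinity. Choose it to grow slowly enough that $\sigma$ still tends to zero
and infinite limits among $t,u$ stay infinite. Finite limits become zero, the
disks are in standard position, and Lemma~\ref{lem:twins} applies.

Suppose now that $t$ and $u$ are finite. Then
$c_2=c_3+\nu(\theta)-\nu(\phi)$ obeys the same estimates as $c_3$. In the
coordinates $(s,h)=(x/\sigma,y/\sigma^2)$, the lower boundary of $D_1$ and the
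upper boundaries of $D_2,D_3$ converge, uniformly for bounded $s$, to parabolas
\[
f(s)=b_1+\tfrac12(s-a_1)^2,\qquad g_i(s)=b_i-\tfrac12(s-a_i)^2\quad(i=2,3).
\]
Put $\delta=a_3-a_2=u-t\ge0$. The crossing $e$ has limiting abscissa
$s_0=a_3+t$, so
\begin{equation}\label{eq:diff}
g_3(s)-g_2(s)=\delta(s-s_0).
\end{equation}
We distinguish three cases.

\emph{Both $g_2$ and $g_3$ exceed $f$ at some $s$.} Guess, in the coordinates
$(s,h)$, a point interior to all three disks. Apply Lemma~\ref{lem:fan}.

\emph{Each exceeds $f$ somewhere, but never at the same $s$.} Write
$g_i-f=-(s-\alpha_i)(s-\beta_i)$ with $\alpha_i<\beta_i$. By \eqref{eq:diff},
\[
\beta_2\le s_0\le\alpha_3
\qquad\text{and}\qquad
\alpha_3+\beta_3-\alpha_2-\beta_2=\delta.
\]
Hence $s_0<\beta_3<s_0+\delta$, that is, $t<\beta_3-a_3<u$. Fix $\tau$ with
$\beta_3-a_3<\tau<u$. For a small constant $\eta$, guess a rectangle $Z$
containing $c_3$, of width at most $\eta\sigma$ and height at most
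$\eta\sigma^2$. Guess $d$ so that rear semicircles run clockwise from the
angle $(\tau+o(1))\sigma$.

Since $t<\tau<u$, the rear semicircles of the disks centered in $Z$ lie in
$\Sigma$ when $\eta$ is small. They also miss $D_1$. Indeed, a common point
would have $y\ge-O(\sigma^2)$, so it would lie near the top of its circle,
with $s$ bounded and $s\ge a_3+\tau-\eta-o(1)$. Its height would be
$h\le g_3(s)+O(\eta)+o(1)$. For small $\eta$ such values of $s$ exceed
$\beta_3$ by a constant, so $h$ is less than $f(s)$ by a constant, a
contradiction. Thus all points of $P$ on these semicircles lie in $D_3$, and
Lemma~\ref{lem:track} gives a schedule for $D_3$. Reflection gives one for
$D_2$, and upper semicircles give one for $D_1$. Apply
Lemma~\ref{lem:triple}.

\emph{One of them never exceeds $f$.} By symmetry, assume
$\kappa=\min(f-g_3)\ge0$. We have $\kappa=b_1-b_3+(a_1-a_3)^2/4$, and so
$|c_1-c_3|=2+\kappa\sigma^2+o(\sigma^2)$. Guess the midpoint of $c_1c_3$ with
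error $(o(\sigma),o(\sigma^2))$. Guess the direction of $c_1-c_3$, which is
within $O(\sigma)$ of vertical, with error $o(\sigma)$. In the resulting
frame, both $c_1$ and $-c_3$ have the form
\[
(o(\sigma),\ 1+\kappa\sigma^2/2+o(\sigma^2)).
\]
If $\kappa>0$, the new $x$-axis separates $D_1$ from $D_3$, and
Lemma~\ref{lem:split} applies. If $\kappa=0$, the disks are in standard
position. Define $t,u$ afresh in this frame. Divide $\sigma$ by a guessed
factor that tends to infinity, slowly enough that standard position is kept
and zero limits among $t,u$ stay zero. Nonzero limits become infinite, and the
diameter $4-\gamma$ is now at most $4-800\sigma^2$. Apply
Lemma~\ref{lem:twins}.
\end{proof}

\section{Three-Centers}

The preceding lemmas account for every configuration.

\begin{theorem}\label{thm:dec}
In deterministic time $O(n\log^{O(1)}n)$ we can decide whether $n$ points in
the plane can be covered by three unit disks, and find a cover if one exists.
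\end{theorem}

\begin{proof}
We finish the proof of the claim in Section~\ref{sec:guess}. Number the disks
so that $c_1,c_3$ are the farthest pair of centers, and let
$\Lambda\in[0,\infty]$ be the limit of their distance. If $\Lambda>2$, apply
Lemma~\ref{lem:split} with a guessed disk $\Phi$ slightly larger than $D_1$.

Otherwise, after translating an anchor to the origin, we may assume that the
centers converge to points $\bar c_1,\bar c_2,\bar c_3$. Let $R$ be the radius
of the smallest disk containing these points. If $R<1$, guess the center of
that disk and apply Lemma~\ref{lem:fan}.

Suppose $R\ge1$ and the limit points form an acute triangle, with angles
$A_1,A_2,A_3$. Then $R$ is its circumradius. The arc of $\partial B(\bar c_1)$
within $B(\bar c_2)$ is centered on the direction of $\bar c_2$, and has
half-angle $\arccos(R\sin A_3)\le\pi/2-A_3<A_1$. Similarly, the arc within
$B(\bar c_3)$ has half-angle at most $\pi/2-A_2<A_1$. Both lie in one arc of
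angle
\[
A_1+(\pi/2-A_3)+(\pi/2-A_2)=2A_1<\pi.
\]
So some closed semicircle of $\partial B(\bar c_1)$ is at positive distance
from the other two limit disks. Lemma~\ref{lem:track}, with a small guessed
square, gives a schedule that captures $P\cap D_1$. The same holds for $D_2$
and $D_3$, and Lemma~\ref{lem:triple} applies.

In the remaining case the smallest disk has diameter $\bar c_1\bar c_3$, so
$\Lambda=2$ and $R=1$. Let $m$ be its center. If $|\bar c_2-m|<1$, a guessed
disk $\Phi$ slightly larger than $D_1$ meets $D_3$ only near $m$, inside
$D_2$, and Lemma~\ref{lem:split} applies. If $\bar c_2$ equals $\bar c_3$, or
symmetrically $\bar c_1$, Lemma~\ref{lem:pinch} applies.

Otherwise $|\bar c_2-m|=1$ and $\bar c_2$ is off the line $\bar c_1\bar c_3$.
Guess a frame in which $c_1$ and $c_3$ are within $\varepsilon\to0$ of $(0,1)$
and $(0,-1)$, the circle $\partial D_2$ passes within $\varepsilon$ of the
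origin, and $c_2$ lies to the left. Guess $\sigma\to0$ so slowly that
$\varepsilon=o(\sigma^2)$. Lemma~\ref{lem:cross} applies.

We succeed in every case, so the sequence of failures does not exist. Hence
some fixed $\mathcal A_k$ is correct on all inputs.
\end{proof}

\begin{theorem}\label{thm:opt}
A three-center of $n$ points in the plane can be computed in deterministic
time $O(n\log^{O(1)}n)$.
\end{theorem}

\begin{proof}
Assume there are at least four distinct points, so that the optimal radius
$r^*$ is positive. We use Megiddo's parametric search \cite{Meg-PS}. Run the
decision algorithm on the input scaled by $1/r$. Each test that depends on $r$
is a semialgebraic condition of constant complexity in $r$ and $O(1)$ input
points, so its outcome changes at $O(1)$ values of $r$.

These tests can be arranged in polylogarithmically many batches of $\Ot(n)$
tests, each batch depending only on the outcomes of earlier ones. Choosing
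anchors and classifying points takes $O(1)$ batches. Sorting is done by a
network of depth $O(\log^2n)$ \cite{Bat}. Diameters, farthest-point Voronoi
diagrams, one-centers, and two-centers of sets of input points are computed
independently of $r$, and then compared with $r$ in parallel. The two points
added in Lemma~\ref{lem:pinch} do depend on $r$. We find their farthest
neighbors by sorting, treat them as separate ranges in
Lemma~\ref{lem:range}, and omit them from the two-center computation and the
final check. All queries to Lemma~\ref{lem:range}, and the binary searches
made of them, fall into a constant number of stages of independent searches,
except in Lemma~\ref{lem:search}, which needs one stage per level of its tree.
The remaining work uses only indices.

We simulate the algorithm while maintaining an interval $(r_0,r_1]$ containing
$r^*$, such that every test so far has a constant outcome on $(r_0,r_1)$. For
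each batch, sort the critical values of its tests, and locate $r^*$ among them
by $O(\log n)$ calls to Theorem~\ref{thm:dec}. At the end, the algorithm gives
the same answer for all $r\in(r_0,r_1)$. The answer is negative just above
$r_0$, so $r^*=r_1$. One more call produces the disks.
\end{proof}

\begin{corollary}
A four-center of $n$ points in the plane can be computed in deterministic time
$O(n^3\log^{O(1)}n)$.
\end{corollary}

\begin{proof}
The optimal radius is determined by at most three points, so we can perform a
binary search among $O(n^3)$ values. For each value tested, one disk may be
assumed to be centered at an input point or to have two input points on its
boundary. Try these $O(n^2)$ disks, and apply Theorem~\ref{thm:dec} to the
points left uncovered.
\end{proof}

\section{Conclusions and Open Problems}

Planar three-centers, like two-centers, can be found in time within a
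polylogarithmic factor of linear. We have not tried to reduce the power of the
logarithm, and our compactness argument gives no explicit value for the
constant number of guesses. Is there a practical version of the algorithm? Can
the time be brought down to $O(n\log n)$?

Together with the reduction of Blank et al.\ \cite{BBC}, our result raises the
question of the exact complexity for four and five disks. Our method depends
on confining all but one of the disks to schedules. It is unclear how to do
this when four circles nearly pass through one point and their centers form a
rectangle, because then no disk has a closed semicircle clear of the others.
Can four-centers nevertheless be found in near-quadratic time?

\end{document}
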